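\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Sht}{\mathrm{Sht}}\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\res}{\mathrm{res}}\newcommand{\ev}{\mathrm{ev}}
\newcommand{\coev}{\mathrm{coev}}\newcommand{\std}{\mathrm{std}}
\newcommand{\Fg}{\mathfrak g}\newcommand{\Fh}{\mathfrak h}\newcommand{\Fn}{\mathfrak n}
\newcommand{\BA}{\mathbb A}\newcommand{\BF}{\mathbb F}\newcommand{\BP}{\mathbb P}
\newcommand{\CE}{\mathcal E}\newcommand{\CF}{\mathcal F}\newcommand{\CH}{\mathcal H}
\newcommand{\CL}{\mathcal L}\newcommand{\CO}{\mathcal O}\newcommand{\CT}{\mathcal T}
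\newcommand{\CV}{\mathcal V}\newcommand{\CX}{\mathcal X}\newcommand{\CZ}{\mathcal Z}

\begin{document}
\title[Periods, central values and multiplicities]{Periods, Central $L$-values and the Epsilon Dichotomy for Spherical Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that over a global function field, a cusp form with irreducible Langlands parameter and nonzero period has a nonzero central $L$-value. The result applies to the Bessel models of Gan--Gross--Prasad, to the Ginzburg--Rallis model and to all the strongly tempered models of Wan and Zhang, with arbitrary ramification and for every inner form. We then determine the Ginzburg--Rallis multiplicity of supercuspidal representations of $\PGL_6$ in terms of the exterior cube root number. This is done over every local field of positive characteristic, and over $p$-adic fields that are sufficiently ramified relative to the level.
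\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a non-archimedean local field, $G$ a connected reductive group over $F$, $H$ a spherical subgroup, and $\xi$ a character of $H(F)$. For an irreducible smooth representation $\pi$ of $G(F)$, put
$$m(\pi)=\dim\Hom_{H(F)}(\pi,\xi).$$
In \cite{Wan}, Wan proposed a formula for $m(\pi)$ in terms of the Harish-Chandra character of $\pi$, extending Waldspurger's formula for the Gan--Gross--Prasad models. For strongly tempered pairs, such formulas are used to show that a tempered $L$-packet has exactly one distinguished member. One then wants to know which member it is. Wan and Zhang \cite{WZ1,WZ2} conjecture that the answer is given by root numbers of a symplectic representation of ${}^LG$, and that the corresponding central $L$-value controls the global period.

The basic example beyond the Gan--Gross--Prasad models is the Ginzburg--Rallis model \cite{GR}. Let $D$ be a quaternion algebra, possibly split, and let
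$$G=\PGL_3(D),\qquad H=\PGL_1(D)\ltimes N,\qquad \xi(n)=\psi(\mathrm{Trd}(n_{12}+n_{23})),$$
where $N$ is the upper triangular unipotent subgroup. Let $\pi$ be a supercuspidal representation of $\PGL_6(F)$ with parameter $\phi$, and let $\pi_D$ be its Jacquet--Langlands transfer to the nonsplit form. In characteristic $0$, Wan's multiplicity formula gives $m(\pi)+m(\pi_D)=1$ \cite{Wan19}. The epsilon dichotomy conjecture \cite{Jiang,WZ2} predicts that
\begin{equation}\label{dich}
m(\pi)=\frac{1+\epsilon(\frac12,\wedge^3\phi)}2,\qquad m(\pi_D)=\frac{1-\epsilon(\frac12,\wedge^3\phi)}2 .
\end{equation}
The results on the root number in \cite{Wan19,WZ2} rest on parabolic induction and endoscopy, which do not reach irreducible $\phi$. Globally, Ginzburg and Rallis conjectured that a nonzero period forces $L(\frac12,\wedge^3)\ne0$. Over number fields, Pollack, Wan and Zydor \cite{PWZ} proved this for split $D$ using residues of Eisenstein series on $E_6$. That method is unavailable when $D$ is a division algebra, because $\GL_3(D)$ does not occur in a Levi subgroup of a form of $E_6$.

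In this paper we give one argument that relates periods to central values for all these models over function fields, and we deduce cases of \eqref{dich}.

\subsection{Main results}
Let $k$ be a global function field. V.~Lafforgue \cite{Laf} decomposed the space of cusp forms on $G(\BA)$ into subspaces $\Fh_\sigma$ indexed by Langlands parameters. We call $\sigma$ \emph{irreducible} if its image lies in no proper parabolic subgroup of ${}^LG$. This is expected for all tempered cusp forms.

\begin{thm}\label{main}
Assume that the characteristic is good for $G$ and that $G$ has no split central torus. Let $(G,H,\xi)$ be one of the following models over $k$, for any inner form, and let $r$ be the representation of ${}^LG$ listed for it in Section \ref{models}.
\begin{enumerate}
\item A Bessel model of special orthogonal or unitary groups.
\item One of the ten strongly tempered models of \cite{WZ1}, with $G$ adjoint. These include the Ginzburg--Rallis model and the $E_7$ model.
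\item A linear, twisted linear or unitary Friedberg--Jacquet model, with $G$ adjoint.
\end{enumerate}
If $\sigma$ is irreducible and some $f\in\Fh_\sigma$ satisfies $\int_{H(k)\backslash H(\BA)}f(h)\xi(h)\,dh\neq0$, then $L(\frac12,r\circ\sigma)\ne0$.
\end{thm}

This follows from Theorem \ref{general}, whose hypotheses are finitely many conditions on weights. No assumption is made on the ramification of $f$, and this is what allows us to draw local conclusions.

\begin{thm}\label{local}
Let $\pi$ be a supercuspidal representation of $\PGL_6(F)$.
\begin{enumerate}
\item If $F$ has positive characteristic, then \eqref{dich} holds.
\item Given $q$ and $n$, there is an integer $e_0$ with the following property. If $F$ is $p$-adic with residue field $\BF_q$ and absolute ramification index at least $e_0$, and $\pi$ has a nonzero vector fixed by the $n$-th principal congruence subgroup, then \eqref{dich} holds.
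\end{enumerate}
\end{thm}

The primes $p=2,3$, where $\phi$ can be wild, are included.

\begin{rmk}
We do not prove the converse of Theorem \ref{main}, and we prove nothing over number fields. We also do not obtain \eqref{dich} for $p$-adic fields of small ramification. Over number fields, analogues of Theorem \ref{main} are known for several of these models by methods specific to each; see \cite{JZ,PWZ,MOY}.
\end{rmk}

The proof uses the cycles defined by $H$ on the stack of $G$-shtukas with two legs, as in the work of Yun and Zhang \cite{YZ}. There are two such cycles, one for each ordering of the legs, and partial Frobenius takes one to the other. They agree away from the diagonal, and we show that their difference is a nonzero multiple of the period. A central zero gives an eigenclass of partial Frobenius on which the two cycles take the same value, so the period must vanish.

The idea that such a commutator is a symplectic pairing comes from Ben-Zvi, Sakellaridis and Venkatesh \cite{BZSV}. It was developed by Liu and Wang \cite{LW}, whose work is the closest to ours. They construct a Clifford algebra action on geometric periods of everywhere unramified Hecke eigensheaves, for smooth affine spherical varieties. We work directly with cycles, which removes the need for eigensheaves and allows level structures and nonsplit groups. We also treat Whittaker inductions, where the cycles are not closed.

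Section 2 fixes the setting and states the general theorem. In Section 3 we compute the commutator on the affine Grassmannian, and in Section 4 we transfer it to shtukas. Section 5 proves the general theorem, and Section 6 checks its hypotheses for the models above. Theorem \ref{local} is proved in Section 7.

\section{Preliminary}

\subsection{Notation}
Let $k$ be the function field of a smooth projective geometrically connected curve $C/\BF_q$ of characteristic $p$. Fix $\ell\neq p$ and identify $\Lambda=\overline{\mathbb Q}_\ell$ with $\mathbb C$. Cohomology is taken over $\overline\BF_q$, and Tate twists are omitted. We write $\mathbb D_X$ for the dualizing complex of $X$. If a cocharacter $\nu$ acts on a vector space $E$, then $E_{\nu=i}$ is the weight space and
$$d_E(\nu)=\sum_{i>0}i\dim E_{\nu=i}.$$

\subsection{Whittaker induction}
Let $G$ be a connected reductive group over $k$ with no split central torus. Let $h$ be a cocharacter of the adjoint group, defined over $k$, on which the simple roots take the values $0$ and $1$. It defines a parabolic subgroup $G_0N$ with $\Fg_0=\Fg_{h=0}$ and $\Fn=\Fg_{h>0}$. Let $\Xi$ be a linear form on $\Fg_{h=1}$, extended by zero to the other weight spaces. Let $H_0\subset G_0$ be a connected reductive subgroup fixing $\Xi$, and put $H=H_0\ltimes N$. Then $\Xi$ defines a homomorphism $H\to\mathbb G_a$. The case $N=1$ is allowed.

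Let $T_0$ be a maximal torus of $H_0$ and $W_0$ its Weyl group. We assume:
\begin{itemize}
\item[(W1)] After a finite separable extension of $k$, the data come from $\overline\BF_q$. Moreover $\ker^1(k,G)=\ker^1(k,H)=1$.
\item[(W2)] The $G_0$-orbit of $\Xi$ is dense in $\Fg_{h=1}^*$, and $\Fn$ is self-dual as a representation of $T_0$.
\item[(W3)] If $\nu$ is a cocharacter of $G_0$ and $\Xi$ vanishes on $\Fg_{\nu<0}$, then $(h,\nu)\geq0$. Here $(\,,)$ is a fixed Weyl-invariant inner product on the cocharacters of the adjoint group.
\end{itemize}
The last two conditions are empty if $N=1$. By (W2), $\rho_N$ is trivial on $T_0$. Hence $G/H$ is affine over a punctured cone over the flag variety $G/G_0N$, so it is quasi-affine.

Fix a nonzero differential $\omega$ on $C$ and a nontrivial character $\psi$ of $\BF_q$. Put $\xi(g)=\psi(\sum_v\mathrm{Tr}\,\mathrm{Res}_v(\Xi(g)\omega))$ for $g\in H(\BA)$. Cusp forms on $G$ have compact support, and we set
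$$\mathcal P(f)=\int_{H(k)\backslash H(\BA)}f(g)\xi(g)\,dg.$$

For $\nu\in X_*(T_0)$ put $\delta(\nu)=d_{\Fg_0}(\nu)-2d_{\Fh_0}(\nu)$. Let $A_\nu$, $B_\nu$, $C_\nu$ be the multisets of $T_0$-weights with value $1$ on $\nu$ in $\Fh_0$, $\Fg_0/\Fh_0$, $\Fn$ respectively. Define
\begin{equation}\label{gamma}
\gamma(\mu)=\sum_{\nu\in W_0\mu}\frac{\prod_{b\in B_\nu}b}{\prod_{a\in A_\nu}a}\Bigl(\sum_{b\in B_\nu}\frac1b+\sum_{c\in C_\nu}\frac1c\Bigr).
\end{equation}

\begin{defn}
We call $\mu\in X_*(T_0)$ \emph{critical} if
\begin{itemize}
\item[(C1)] $\mu$ is minuscule in $G$ and $\delta(\mu)=1$;
\item[(C2)] $\delta(\mu'-\mu'')>0$ for any two distinct conjugates $\mu',\mu''$ of $\mu$ under $W_0$ and the Galois group;
\item[(C3)] $\gamma(\mu)\ne0$.
\end{itemize}
\end{defn}

Under (C1), $\gamma(\mu)$ is a rational number; this follows from Lemma \ref{intersection}. Put $d=\dim\Fh_{\mu=1}$. By (C1) and (W2), $\dim\Fg_{\mu=1}=2d+1$.

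Let $k'$ be the field of definition of the $H_0$-conjugacy class of $\mu$. Let $V$ be the irreducible representation of $\widehat G$ with extremal weight $\mu$. We extend it to the $L$-group over $k'$ so that the Galois group acts trivially on the highest weight line. Let $r=r_\mu$ be its induction to ${}^LG$.

\begin{thm}\label{general}
Assume (W1)--(W3), and let $\mu$ be critical. If $\sigma$ is irreducible and $\mathcal P(f)\ne0$ for some $f\in\Fh_\sigma$, then $L(\frac12,r_\mu\circ\sigma)\ne0$.
\end{thm}

\subsection{Cohomology of shtukas}\label{coh}
Fix a sufficiently small compact open subgroup $K\subset G(\BA)$, and an affine open subset $U\subset C$ over which $K$ is hyperspecial. Let $\CH$ be the complex on $U^2$ given by the compactly supported cohomology of shtukas of level $K$ with coefficient $r\boxtimes r^*$. We use the following results, valid also for nonsplit $G$ \cite[\S12]{Laf}.
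\begin{itemize}
\item[(S1)] $\CH$ has commuting partial Frobenius morphisms $F_1,F_2$, whose product is the Frobenius. They commute with the Hecke operators at places outside $U$. On the diagonal there are creation and annihilation maps $\coev$ and $\ev$, from and to the constant sheaf $C_c(G(k)\backslash G(\BA)/K)$ \cite[\S\S4--5]{Laf}.
\item[(S2)] The cohomology sheaves $\CH^j$ are ind-lisse \cite{Xue}.
\item[(S3)] For $u\in U$, the Hecke operators at $u$ extend to the sheaves $\CH^j$ on $U^2$. On the stalk at $(u,u)$, the operators $F_1^{\deg u}$ and $F_2^{\deg u}$ are killed by the Hecke polynomials of $r$ and $r^*$ at $u$ \cite[\S\S6--7]{Laf}.
\end{itemize}

Let $\sigma$ be irreducible. Its centralizer in $\widehat G$ is finite. By \cite{LL}, each irreducible constituent of each $W\circ\sigma$ is pure. The weights define a torus centralizing $\sigma$, so they all vanish. Thus $W\circ\sigma$ is pure of weight $0$ for every representation $W$ of ${}^LG$.

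\begin{lem}\label{negative}
Let $u\in U$, and let $\mathfrak m$ be the maximal ideal of the spherical Hecke algebra at $u$ defined by $\sigma$. Then $\CH^j_{\mathfrak m}=0$ for $j<0$.
\end{lem}

\begin{proof}
By (S2) it suffices to consider a vector $x$ in the stalk at $(u,u)$. Put $\varphi_i=F_i^{\deg u}$. By Deligne's bound on weights \cite{Del}, $x$ is killed by a polynomial in $\varphi_1\varphi_2$ whose roots have absolute value less than $1$. It is also killed by the two Hecke polynomials in (S3). Modulo $\mathfrak m$, their roots have absolute value $1$. So these three polynomials in $\varphi_1,\varphi_2$ have no common zero over $\mathfrak m$. Therefore $x$ is killed by a Hecke operator outside $\mathfrak m$.
\end{proof}

\begin{lem}\label{LZ}
Let $f\in\Fh_\sigma$ be $K$-invariant, and let $\CV$ be an irreducible constituent of $r\circ\sigma$, of multiplicity $m$. There is a morphism $j:\CV\boxtimes\CV^*\to\CH^0$ commuting with $F_1$ and $F_2$ such that, on the diagonal,
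$$\ev(j(v\otimes v'))=m\langle v,v'\rangle f.$$
The unramified Hecke operators act on the image of $j$ by the eigenvalues attached to $\sigma$.
\end{lem}

\begin{proof}
This is a case of the main result of \cite{LZ}. We recall the argument, to make clear that $G$ need not be split. Assume $f\ne0$.

For a representation $W$ of ${}^LG$, let $\pi_1(U)$ act on $\coev_W(f)$ through the first leg. This vector is Hecke-finite, so it generates a continuous finite dimensional representation $M_W$ \cite[\S8]{Laf}. Let $\CO$ be the algebra of framed excursion operators \cite[\S6]{LZ} modulo the annihilator of $f$. It has an action of $\widehat G$ and a universal homomorphism $\tilde\sigma:\pi_1(U)\to{}^LG(\CO)$. The module $M_W$ is the span of the matrices $W(\tilde\sigma(g))$ in $\mathrm{End}(W)\otimes\CO$, and $\ev$ is the trace applied to $f$. Taking $W$ faithful shows that $\CO$ is finitely generated.

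The points of $\mathrm{Spec}\,\CO$ are homomorphisms with semisimplification $\sigma$, hence conjugates of $\sigma$. Its tangent vectors at $\sigma$ are continuous cocycles with values in $\mathrm{Ad}\,\sigma$. Now $H^1(\pi_1(U),\mathrm{Ad}\,\sigma)=0$, because $\mathrm{Ad}\,\sigma$ has no invariants and its geometric $H^1$ has weights at least $1$. So $\mathrm{Spec}\,\CO$ is the reduced orbit of $\sigma$.

Consequently $M_r$ is the image of the group algebra under $r\circ\sigma$, with the two legs acting by left and right multiplication. It has $\mathrm{End}(\CV)$ as a direct summand, and (S2) spreads this out over $U^2$. The Hecke operators are excursion operators, so they act as stated.
\end{proof}

\section{The commutator on the affine Grassmannian}

\subsection{Two cycles}
Shrink $U$ so that $\omega$ has no zero or pole on it, the data $(G,H_0,h,\Xi)$ extend over it and are \'etale locally constant, and $k'$ defines an \'etale cover $U'\to U$. Put
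$$B=U'\times U',\qquad \Delta=U'\times_UU',\qquad B^\circ=B-\Delta,$$
and let $\Delta_0\subset\Delta$ be the diagonal of $U'$.

Let $\widetilde\Gr\to B$ classify chains of $G$-bundles $\CE_0\dashrightarrow\CE_1\dashrightarrow\CE_2$ with $\CE_0$ trivial. The first modification has type $\mu$ at $x_1$, and the second has type $-\mu$ at $x_2$. Define $\widetilde\Gr{}'$ by performing the modification at $x_2$ first. Both are smooth and proper over $B$, of relative dimension $4d+2$. Forgetting $\CE_1$ gives maps $\beta,\beta'$ onto the same subscheme $\Gr$ of the Beilinson--Drinfeld Grassmannian, and these maps are isomorphisms over $B^\circ$. By the fusion construction \cite{MV},
$$S:=R\beta_*\Lambda[4d+2]=R\beta'_*\Lambda[4d+2]$$
is the intermediate extension from $B^\circ$. We write $e$ for the base point of $\Gr|_\Delta$. Over $\Delta_0$ we have the maps $\coev:\Lambda_e\to S|_{\Delta_0}$ and $\ev:S|_{\Delta_0}\to\Lambda_e$, whose composite is $\dim V$.

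Since $G/H$ is quasi-affine, the Grassmannian $\Gr_H$ is locally closed in that of $G$. Let $Y$ be the $L^+H$-orbit of $t^\mu$. It is the $H$-orbit of $t^\mu$ in the flag variety $\Gr_G^\mu$. It has dimension $d$ and is an affine bundle over the closed orbit $Y_0=H_0t^\mu$. Its $T_0$-fixed points are the $t^\nu$ with $\nu\in W_0\mu$.

Let $Z\subset\widetilde\Gr$ and $Z'\subset\widetilde\Gr{}'$ classify the chains of $H$-bundles whose modifications lie in the orbits of $t^{\mu}$ and $t^{-\mu}$. They are smooth of dimension $2d+2$, and they have the same restriction $Z^\circ$ to $B^\circ$.

Let $\CT\subset\Gr\cap\Gr_H$ be the locus where the induced modification of $H_0$-bundles is a composite of modifications of types $\mu$ and $-\mu$. Let $\CT_1$ be the closure of $Z^\circ$ in $\CT$. The residue of $\Xi\cdot\omega$ is an $L^+H$-invariant function $\res:\Gr_H\to\BA^1$. It vanishes on $Z^\circ$, hence on $\CT_1$. Let $\CL$ be the pullback by $\res$ of the Artin--Schreier sheaf. It is canonically trivial on $\CT_1$.

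The closure of $Z^\circ$ in $\beta^{-1}(\CT_1)$ has a fundamental class
$$\zeta\in H^{BM}_{4d+4}(\beta^{-1}\CT_1)=\Hom(S,\mathbb D_{\CT_1}[-2]).$$
Using $\beta'$ we get a class $\zeta'$ in the same group. The two classes agree over $B^\circ$, and $H^{BM}_{4d+5}(Z^\circ)=0$. So $\zeta-\zeta'$ is the image of a unique class
\begin{equation}\label{eta}
\eta\in\Hom\bigl(S|_\Delta,\mathbb D_{\CT_1|_\Delta}[-2]\bigr).
\end{equation}
All these classes are $L^+H$-equivariant. By uniqueness, the formation of $\eta$ commutes with smooth pullback.

\begin{prop}\label{commutator}
There is a constant $c\ne0$ with the following property. Let $x$ be a geometric generic point of $\Delta$. The image of $\eta$ in $\Hom_{L^+H}(S\otimes\CL,\mathbb D_{\CT_x})$ is zero if $x\notin\Delta_0$. If $x\in\Delta_0$, it is $c\cdot\ev$, supported at $e$.
\end{prop}

\subsection{Vanishing away from the base point}
\begin{lem}\label{vanishing}
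The complex $R\Gamma_c(\CT_x-\{e\},S\otimes\CL)$ lies in negative degrees. The point $e$ belongs to $\CT_x$ only if $x\in\Delta_0$.
\end{lem}

\begin{proof}
Stratify $\CT_x$ by the orbit $\Gr_G^\lambda$ containing a point and the orbit $\Gr_{H_0}^\nu$ containing its image. We have $\nu=\mu'-\mu''$ for two conjugates of $\mu$, and $\nu=0$ occurs only over $\Delta_0$.

The dimension estimate for semi-infinite orbits \cite[Theorem 3.2]{MV} and the triviality of $\rho_N$ on $T_0$ give
$$\dim(LN\cdot t^\nu\cap\Gr_G^\lambda)\le\tfrac12\bigl(d_\Fg(\lambda)-d_{\Fg_0}(\nu)\bigr).$$
So the stratum has dimension at most $\frac12(d_\Fg(\lambda)-\delta(\nu))$. On $\Gr^\lambda_G$ the complex $S$ lies in degrees at most $-d_\Fg(\lambda)$. The stratum therefore contributes only in degrees at most $-\delta(\nu)$. By (C2), this settles the case $\nu\ne0$.

Suppose $\nu=0$ and $\lambda\ne0$. It suffices to show that $\CL$ is nonconstant on every component $\Sigma$ of $LN\cdot e\cap\Gr_G^\lambda$ of dimension $\frac12d_\Fg(\lambda)$. Such a component is stable under $G_0$ and $h$, and $\res$ has weight one under $h$. So $\CL$ is nonconstant on $\Sigma$ unless $\res|_\Sigma=0$.

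If $\res|_\Sigma=0$, then by (W2) the residue of every linear form on $\Fg_{h=1}$ vanishes on $\Sigma$. The residues of the simple root coordinates of $G_0$ vanish on $LN\cdot e$. Thus $\Sigma$ is a Mirkovi\'c--Vilonen cycle of weight $0$ in $\Gr_G^\lambda$ on which the Whittaker character of the maximal unipotent group vanishes. For $\lambda\ne0$ this contradicts the geometric Casselman--Shalika formula \cite{NP}, by which the twisted cohomology of $\mathrm{IC}_\lambda$ along the semi-infinite orbit of weight $0$ is zero.
\end{proof}

\subsection{An intersection number}
\begin{lem}\label{boundary}
At every point $gt^\mu$ of $\overline Y-Y$, with $g\in G$, the form $\Xi$ is nonzero on $\mathrm{Ad}(g)\Fg_{\mu=-1}$.
\end{lem}

\begin{proof}
The set of points where this fails is projective and stable under $h$. If it is nonempty, it contains an $h$-fixed point $t^{\mu'}$, where $\mu'$ is a cocharacter of $G_0$ conjugate in $G$ to $\mu$. Then $(h,\mu')\ge0$ by (W3). Applying (W3) to $\pm\mu$ gives $(h,\mu)=0$.

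Now $Y=NY_0$ is the intersection of $\overline Y$ with the attracting set $NG_0t^\mu$ of $h$. Up to a fixed factor, $(h,\mu')$ is the weight of $h$ on an ample line bundle at $t^{\mu'}$. Hence it is strictly smaller at the fixed points of $\overline Y-Y$ than on $Y_0$. This gives $(h,\mu')<0$, a contradiction.
\end{proof}

For the next lemma, replace $U'$ and $U$ by $\BP^1_{\overline\BF_q}$, with canonical bundle $\Omega$. Take the constant split data, twisted by $\Omega$ through $h$. Then $\Xi$ is a homomorphism $H\to\Omega$, and $\res$ is globally defined.

Let $\CF\subset\widetilde\Gr|_\Delta$ and $\CF'\subset\widetilde\Gr{}'|_\Delta$ be the preimages of $e$. They are bundles over $\BP^1$ with fibres $\Gr_G^{\pm\mu}$. Let $\overline Z$ and $\overline Z{}'$ be the closures of $Z$ and $Z'$. These four varieties have dimension $2d+2$, which is half that of $\widetilde\Gr$.

\begin{lem}\label{intersection}
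We have $\CF\cdot\overline Z=\CF'\cdot\overline Z{}'=2(-1)^d\gamma(\mu)$.
\end{lem}

\begin{proof}
The intersection $\CF\cap\overline Z$ lies in the bundle over $\BP^1$ with fibre $\overline Y$. Write $\mathbf Y$ for the bundle with fibre $Y$. Let $\alpha$ be the refined intersection class, in the $T_0$-equivariant Borel--Moore homology of $\CF\cap\overline Z$.

We first show that the boundary does not contribute, by the cosection argument of Kiem and Li \cite{KL}. The differential of $\beta$ maps the normal bundle $\mathcal N$ of $\CF$ to the normal space of the base section, which consists of polar parts of $\Fg$-valued functions. Composing with the residue of $\Xi$ gives an equivariant map $s:\mathcal N\to\CO$. Near the base section, $\beta(\overline Z)$ lies in $\Gr_H\cap\{\res=0\}$. So the normal cone of $\CF\cap\overline Z$ in $\overline Z$ lies in the kernel of $s$. Where $s$ is surjective, $\alpha$ is therefore a multiple of $c_1(\CO)$, hence zero.

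At $gt^\mu$, the directions in $\mathcal N$ that move the second modification form the space $\mathrm{Ad}(g)\Fg_{\mu=-1}\otimes\Omega^{-1}$, and $s$ restricts to $\Xi$ on it. By Lemma \ref{boundary}, $s$ is surjective outside $\mathbf Y$. So $\alpha$ comes from a proper invariant subset of $\mathbf Y$.

Along $\mathbf Y$ we have $\overline Z=Z$, and the intersection is clean. The excess bundle has rank $d+1$, and its fibre at $t^\nu$ is $(\Fg/\Fh)_{\nu=-1}\otimes\Omega^{-1}$. By the localization theorem, $\deg\alpha$ is a sum over the fixed curves $\BP^1\times\{t^\nu\}$ for $\nu\in W_0\mu$.

Put $\kappa=c_1(\Omega)$. For $c\in C_\nu$, let $n_c$ be the $h$-weight of the corresponding line in $\Fn$. The normal bundle of the fixed curve in $\mathbf Y$ has Chern roots $a$ for $a\in A_\nu$ and $c+n_c\kappa$ for $c\in C_\nu$. The excess bundle has Chern roots $-b-\kappa$ for $b\in B_\nu$ and $-c-(n_c+1)\kappa$ for $c\in C_\nu$. Hence
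$$\deg\alpha=(-1)^{d+1}\sum_{\nu\in W_0\mu}\int_{\BP^1}\frac{\prod_{b}(b+\kappa)}{\prod_aa}\prod_c\frac{c+(n_c+1)\kappa}{c+n_c\kappa}.$$
Since $\kappa^2=0$ and $\int\kappa=-2$, this equals $2(-1)^d\gamma(\mu)$.

For the second intersection number, replace $\mu$ by $-\mu$. The representations $\Fh_0$, $\Fg_0/\Fh_0$ and $\Fn$ are self-dual, and \eqref{gamma} is homogeneous of degree $0$. So $\gamma(-\mu)=\gamma(\mu)$.
\end{proof}

\subsection{The proof of Proposition \ref{commutator}}
By Lemma \ref{vanishing}, $R\Gamma_c(\CT_x,S\otimes\CL)$ lies in degrees at most $0$. Its $H^0$ vanishes if $x\notin\Delta_0$. If $x\in\Delta_0$, its $H^0$ is the line $H^0(S_e)$. Since $L^+H$ is connected, the Hom group in the proposition is dual to this $H^0$. So the image of $\eta$ is zero in the first case. In the second case it is $c\cdot\ev$, where $c\dim V=\eta\circ\coev$.

The number $\eta\circ\coev$ depends only on a neighbourhood of $e$. It does not involve $\omega$, and it is unchanged by \'etale localization. So we may compute it over $\BP^1$, in the setting of Lemma \ref{intersection}. There we define $\eta$ on the closure of $Z^\circ$ in the projective variety $\Gr$.

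The space $\Hom(\Lambda_e,S|_\Delta)$ is a line. It is spanned by $\coev$, by $[\CF]$, and by $[\CF']$. We claim that $[\CF']=-[\CF]$. On both $\widetilde\Gr$ and $\widetilde\Gr{}'$, let $L$ be the determinant of the tangent bundle along the choice of the modification at $x_1$. These two line bundles agree over $B^\circ$. So the identification of the cohomology of the fibres given by $S$ preserves $c_1(L)^{2d+1}$, as well as the Poincar\'e pairing. On a fibre of $\CF$, the bundle $L$ is anticanonical. On a fibre of $\CF'$ it is canonical, because there the modification at $x_1$ undoes the one at $x_2$. The two fibres are isomorphic flag varieties of odd dimension, so the degrees of $L$ on them are opposite and nonzero. This proves the claim.

Push $\zeta-\zeta'$ forward to $\BP^1\times\BP^1$, restrict it to the diagonal, and evaluate on $[\CF]$. The diagonal has self-intersection $2$, so
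$$2\,\eta\circ[\CF]=\CF\cdot\overline Z+\CF'\cdot\overline Z{}'=4(-1)^d\gamma(\mu).$$
This is nonzero by (C3), and so $c\neq0$. \qed

\section{Special cycles on shtukas}

Let $\widetilde\Sht$, $\widetilde\Sht{}'$ and $\Sht$ be the stacks of $G$-shtukas of level $K$ over $B$ whose modifications are described by $\widetilde\Gr$, $\widetilde\Gr{}'$ and $\Gr$. The first two are smooth. We again write $S$ for the pullback of $S$ to $\Sht$. The complex $\CH$ is the direct image with compact support of $S$ along $\Sht\to B\to U^2$. Equivalently, it is the direct image of $\Lambda[4d+2]$ from either smooth stack.

The partial Frobenius $\mathrm{Fr}_1:\widetilde\Sht\to\widetilde\Sht{}'$ moves the first modification to the end of the chain. It is a finite universal homeomorphism. In the normalization of \cite{Laf},
\begin{equation}\label{F1}
F_1=q^{-(2d+1)/2}\,\mathrm{Fr}_1^*.
\end{equation}

Choose a smooth affine model of $H$ over $C$ with connected fibres that extends the given one over $U$. We take it so small outside $U$ that it maps to the model of $G$ defining $K$, and that $\Xi\cdot\omega$ extends to a homomorphism to $\Omega_C$. Let $K_H\subset K$ be its group of integral points. We obtain a function
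$$a:\Bun_H\to H^1(C,\Omega_C)=\BA^1.$$
By (W1), $\Bun_H(\BF_q)=H(k)\backslash H(\BA)/K_H$, and $\psi\circ a=\xi$ on this set.

The stack of $H$-shtukas with two legs has a smooth map to its local model $[L^+H\backslash\Gr_H]$, where $L^+H$ is replaced by a jet group on each bounded part \cite{Var,AH}. Let $T$, $T_1$ and $\CZ^\circ$ be the preimages of $\CT$, $\CT_1$ and $Z^\circ$. On $T$ we have
\begin{equation}\label{AS}
a^q-a=\res,
\end{equation}
with the appropriate sign in the definition of $\res$. In particular $a$ takes values in $\BF_q$ on $T_1$, and $\psi(a)$ is locally constant there.

If $N\ne1$, the map $T\to\Sht$ need not be proper. The next lemma is a sufficient substitute.

\begin{lem}\label{finite}
There is a stack $\overline T$, finite over $\Sht$, that contains $T$ as an open substack and coincides with $T$ over the generic points of $\Delta$.
\end{lem}

\begin{proof}
Embed $X=G/H$ as the orbit of a vector $x_0$ in a representation of $G$. After shrinking $U$, we may assume that this is an embedding over $U$. Extend the representation to the model of $G$ so that $x_0$ is integral.

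Let $\CX$ classify $G$-shtukas together with a section $s$ of the associated vector bundle that is fixed by the shtuka structure. Locally on $\Sht$, the last condition expresses the $q$-th powers of the coordinates of $s$ as linear forms in these coordinates. So $\CX$ is finite over $\Sht$.

At a closed point $v$ away from the legs, the shtuka is \'etale, and it is trivialized on a pro-\'etale $K_v$-torsor. In such a trivialization $s$ is fixed by Frobenius. So the germ of $s$ at $v$ defines a $K_v$-orbit of vectors over $k_v$, which is constant on connected families whose legs avoid $v$.

An $H$-shtuka gives a point of $\CX$. Conversely, a point of $\CX$ comes from an $H$-shtuka exactly when $s$ takes values in $X$ over $U$ and its germs at the points $v\notin U$ lie in $K_vx_0$. The remaining choice is a reduction of level from $K\cap H(\BA)$ to $K_H$, which is finite \'etale. The bound on the $H_0$-modification is a closed condition. Thus $T$ is finite over a locally closed substack $\CX^\circ$ of $\CX$. By Zariski's main theorem, it extends to a stack $\overline T$ finite over the closure of $\CX^\circ$.

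Consider a geometric point of this closure over a generic point of $\Delta$. Its two legs lie over a single point $x$ of $U$, which is not defined over $\overline\BF_q$. By the constancy of germs, the conditions at $v\notin U$ hold, and $s$ takes values in $X$ at all $\overline\BF_q$-points of $U$. Hence the set $\Sigma$ of points of $U$ where $s\notin X$ is finite and contains no $\overline\BF_q$-point.

Since $s$ is fixed by the shtuka structure, $\Sigma$ and $\mathrm{Frob}(\Sigma)$ agree away from $x$. They have the same cardinality, so they are equal. A finite Frobenius-stable set consists of $\overline\BF_q$-points. Thus $\Sigma$ is empty and the point lies in $\CX^\circ$.
\end{proof}

Consider the cycle $\CZ^\circ$, with each component weighted by $\psi(a)$. Its closures over $\widetilde\Sht$ and $\widetilde\Sht{}'$ are cycles of dimension $2d+2$, finite over these stacks by Lemma \ref{finite}. Integration over them defines linear forms
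$$z,\,z':H^2_c(U^2,\CH)=H^2_c(\Sht,S)\longrightarrow\Lambda.$$

\begin{prop}\label{relation}
Let $y\in H^2_c(U^2,\CH)$.
\begin{enumerate}
\item We have $z(F_1y)=q^{1/2}z'(y)$.
\item There is a morphism $\theta:\CH|_U\to\Lambda$ on the diagonal $U\subset U^2$ such that
$$z(y)-z'(y)=\int_U\theta(y|_U).$$
On $\CH^0|_U$ it equals $c'\,\mathcal P\circ\ev$ for a constant $c'\ne0$.
\end{enumerate}
\end{prop}

\begin{proof}
The stacks of chains of $H$-shtukas modelled on $Z$ and $Z'$ are smooth of dimension $2d+2$, and $\CZ^\circ$ is dense in each. Partial Frobenius maps the first homeomorphically onto the second, and it preserves $a$ because $\res$ vanishes on each step. In local coordinates it raises to the $q$-th power the $d+1$ coordinates of the first leg and its modification, and it preserves the others. So it has degree $q^{d+1}$, and the same holds on the closures. Together with \eqref{F1}, this proves (1).

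For (2), let $\overline T_1$ be the closure of $\CZ^\circ$ in $\overline T$. The two weighted cycles define classes in $\Hom(S,\mathbb D_{\overline T_1}[-2])$ that agree over $B^\circ$. As in \eqref{eta}, their difference comes from a unique class $\eta_\Sht$ over $\Delta$. Push $\eta_\Sht$ forward along the finite map $\overline T_1\to\Sht$, and then to $U$. This gives $\theta$ and the displayed identity.

A morphism from $\CH^0|_U$ to $\Lambda$ is determined by its generic stalk. So let $x$ be a geometric generic point of $\Delta$. By Lemma \ref{finite}, $\overline T_x=T_x$. By uniqueness, $\eta_\Sht$ restricts on $T_1$ to $\psi(a)$ times the pullback of $\eta$.

Equation \eqref{AS} trivializes the pullback of $\CL$ to $T$. On $T_1$ this trivialization differs from the canonical one by $\psi(a)$, with the appropriate choice between the Artin--Schreier sheaf and its inverse. So the image of $\eta_\Sht$ in $\Hom(S,\mathbb D_{T_x})$ is the pullback of the class in Proposition \ref{commutator}.

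This class vanishes off $\Delta_0$. On $\Delta_0$ it is $c\cdot\ev$, supported on the preimage of $e$. That preimage is the groupoid $\Bun_H(\BF_q)$, and the trivialization of $\CL$ contributes the weight $\psi(a)=\xi$ on it. The weighted sum over this groupoid is $\mathrm{vol}(K_H)^{-1}\mathcal P$.
\end{proof}

\section{The proof of Theorem \ref{general}}

Let $f\in\Fh_\sigma$ and suppose that $L(\frac12,r\circ\sigma)=0$. We show that $\mathcal P(f)=0$.

Choose $K$ fixing $f$, and choose $U$ and a place $u\in U$ as in Lemma \ref{negative}. Then remove $u$ from $U$, and shrink $U$ as required in Sections 3 and 4. The Hecke algebra at $u$ now acts on the complex $\CH$ and commutes with $F_1$.

By purity, each local $L$-factor is finite and nonzero at $\frac12$. So the $L$-function over $U$ of some irreducible constituent $\CV$ of $r\circ\sigma$ vanishes at $\frac12$. By the Grothendieck--Lefschetz formula, Frobenius has an eigenvector $v\in H^1_c(U,\CV)$ with eigenvalue $q^{1/2}$.

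The kernel of $H^1_c(U,\CV)\to H^1(U,\CV)$ has weights at most $0$ \cite{Del}, so $v$ has nonzero image. By Poincar\'e duality there is $v'\in H^1_c(U,\CV^*)$ with $\int_Uv\cup v'\neq0$. With $j$ as in Lemma \ref{LZ}, put
$$y_0=j(v\boxtimes v')\in H^2_c(U^2,\CH^0).$$
Then $F_1y_0=q^{1/2}y_0$, and $y_0$ is killed by $\mathfrak m$.

By Lemma \ref{negative}, the map
$$H^2_c(U^2,\tau_{\le0}\CH)\to H^2_c(U^2,\CH^0)$$
becomes an isomorphism after localization at $\mathfrak m$. Lift $y_0$ and clear denominators. We obtain a class $y$ in the source that maps to a nonzero multiple of $y_0$ and satisfies $F_1y=q^{1/2}y$.

By Proposition \ref{relation}(1), $z(y)=z'(y)$. The restriction of $\theta$ to $\tau_{\le0}\CH$ factors through $\CH^0$. So Proposition \ref{relation}(2) and Lemma \ref{LZ} give
$$0=\int_U\theta(y_0|_U)=c'm\,\mathcal P(f)\int_Uv\cup v'.$$
Hence $\mathcal P(f)=0$. \qed

\section{The proof of Theorem \ref{main}}\label{models}

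We verify the hypotheses of Theorem \ref{general}. Each model is a form of a split one. The Galois group acts on the centres of $\widehat G$ and $\widehat H_0$ through cyclic quotients, so both $\ker^1$ vanish. This gives (W1).

When $N\ne1$, the form $\Xi$ is given by an even nilpotent element, and $\pm2h$ is an associated cocharacter. In good characteristic its $G_0$-orbit is dense in its weight space, and the associated cocharacter is optimal in the sense of Kempf \cite{Pre}. In type $A$ we apply this in $\mathfrak{gl}_n$. Optimality implies (W3): if $\Xi$ vanished on $\Fg_{\nu<0}$ and $(h,\nu)<0$, then $h+\varepsilon\nu$ would be a better cocharacter for small $\varepsilon>0$. The self-duality of $\Fn$ is visible in each case below, so (W2) holds.

When $N=1$, formula \eqref{gamma} is the localization formula for $\int_Yc_d(\mathcal N_Y)$. Here $\mathcal N_Y$ is the normal bundle of $Y$ in $\Gr_G^\mu$.

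\subsection{The Bessel models}
Here $G=\mathrm{SO}_{n+2m+1}\times\mathrm{SO}_n$ with $n\ge2$ and $H_0=\mathrm{SO}_n$, or the analogous unitary groups with $n\geq1$. As a representation of $H_0$, the space $\Fn$ is a sum of standard representations, their duals and trivial representations. We have $\delta(\nu)=\sum_i|\nu_i|$, so $\mu=(1,0,\dots,0)$ satisfies (C1) and (C2).

The variety $Y_0$ is a quadric or a projective space; let $d_0$ be its dimension. If $\varepsilon_\nu$ is the weight of the standard representation dual to $\nu$, then $B_\nu=A_\nu\cup\{\varepsilon_\nu\}$, and $C_\nu$ consists of $m$ copies of $\varepsilon_\nu$. Hence
$$\gamma(\mu)=(m+1)\chi(Y_0)+\int_{Y_0}c_1(\CO(1))\,c_{d_0-1}(T_{Y_0}).$$
This is positive, since $T_{Y_0}$ and $\CO(1)$ are globally generated. The representation $V$ is the tensor product of the standard representations. In the unitary case $k'$ is the quadratic extension, and $L(s,r\circ\sigma)$ is the Rankin--Selberg $L$-function of the base change.

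\subsection{The Whittaker inductions of the trilinear model}
Seven of the models of \cite{WZ1} are of this kind. The group $G_0$ has type $A_1^3$, and $H_0$ is a form of the diagonal $\PGL_2$, with root $\alpha$. The weights of $H_0$ on $\Fg$ are $0$ and $\pm\alpha$. So the minuscule coweight $\mu$ of $H_0$ is minuscule in $G$. We have $\delta(\nu)=|\alpha(\nu)|$, which gives (C1) and (C2). Each of the two terms of \eqref{gamma} equals $d+1$, so $\gamma(\mu)=2d+2$. The groups and representations are as follows.

\begin{center}
\begin{tabular}{lll}
$G$ (modulo the centre)&$V$&$\gamma(\mu)$\\\hline
$\GL_6$ and $\mathrm{GU}_6$&$\wedge^3$&10\\
$\mathrm{GSp}_{10}$&$\mathrm{Spin}_{11}$&16\\
$\mathrm{GSp}_6\times\GL_2$&$\mathrm{Spin}_7\otimes\std_2$&8\\
$\mathrm{GSO}_8\times\GL_2$&$\mathrm{HSpin}_8\otimes\std_2$&8\\
$\mathrm{GSO}_{12}$&$\mathrm{HSpin}_{12}$&16\\
$E_7$&the $56$-dimensional representation&28
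\end{tabular}
\end{center}

\subsection{The three reductive strongly tempered models}
Consider $(\GL_4\times\GL_2,\GL_2\times\GL_2)$ and its unitary form, modulo the centres, with the first factor of $H$ mapping to $\GL_2$. Then
$$\delta(a;b)=\sum_{i,j}|a_i-b_j|-|b_1-b_2|,$$
which is positive on nonzero cocharacters of $H$. For $\mu=(1,0;1,0)$ we have
$$V=\wedge^2\otimes\std_2,\qquad Y=\BP^1\times\BP^1,\qquad \mathcal N_Y=\CO(1,1)^2\oplus\CO(2,0),\qquad\gamma=6.$$
For $\mu=(0,0;1,0)$ we have $V=\std_4$, $Y=\BP^1$, $\mathcal N_Y=\CO(1)^2$ and $\gamma=2$. Both cocharacters are critical, and we take $r$ to be the sum of the two representations $r_\mu$.

For $(\mathrm{GSp}_6\times\mathrm{GSp}_4,\mathrm G(\mathrm{Sp}_4\times\mathrm{Sp}_2))$, modulo the centres, we have
$$\delta(a_1,a_2;b)=2\sum_i\max(|a_i|,|b|)-2|b|.$$
This is again positive on nonzero cocharacters. Take $\mu=(\frac12,\frac12;\frac12)$, so that $V=\mathrm{Spin}_7\otimes\mathrm{Spin}_5$. Then $Y=Q\times\BP^1$, where $Q$ is the Lagrangian Grassmannian of $\mathrm{Sp}_4$, with tautological bundle $\mathcal S$. The normal bundle is an extension of $T_Q$ and $\mathcal S^*\boxtimes\CO(1)$, and $\gamma=8+8=16$.

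\subsection{The linear models}
Here $(G,H)$ is a form of $(\PGL_{2n},(\GL_n\times\GL_n)/\mathbb G_m)$, and
$$\delta(a;b)=\sum_{i,j}|a_i-b_j|-\sum_{i<j}|a_i-a_j|-\sum_{i<j}|b_i-b_j|.$$
Take $\mu=(e_1;0)$, so that $V=\std$ and $\delta(\mu)=1$. The conjugates of $\mu$ are among the $(e_i;0)$ and $(0;e_i)$ in the linear and twisted linear cases. They are the $(\pm e_i;0)$ in the unitary Friedberg--Jacquet case. On differences of distinct conjugates, $\delta$ is $2$ or $4$. Finally $Y=\BP^{n-1}$ and $\mathcal N_Y=\CO(1)^n$, so $\gamma=n$. This completes the proof of Theorem \ref{main}. \qed

\section{The proof of Theorem \ref{local}}

From now on $(G,H,\xi)$ is the Ginzburg--Rallis model, and $X=H\backslash G$. Every characteristic is good for $G$. Conjugation by $h$ shows that multiplicities do not depend on the additive character. We abbreviate $\epsilon(\frac12,\wedge^3\phi)$ to $\epsilon(\phi)$.

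\subsection{Distinguished representations in positive characteristic}
\begin{prop}\label{necessary}
Let $F=\BF_q((t))$, and let $\pi$ be a supercuspidal representation of $\PGL_6(F)$ with parameter $\phi$. If $m(\pi)\ne0$, then $\epsilon(\phi)=1$. If $m(\pi_D)\ne0$, then $\epsilon(\phi)=-1$.
\end{prop}

\begin{proof}
We globalize by Poincar\'e series, following Prasad and Schulze-Pillot \cite{PS}. Let $k=\BF_q(t)$, with $k_{v_0}=F$. In the first case take $D$ split over $k$. In the second take $D$ ramified exactly at $v_0$ and at one other place $v_1$. Choose a further place $w$ with large residue field. We construct $\Phi=\otimes_v\Phi_v\in C_c^\infty(X(\BA),\xi)$.

At $v_0$, let $\Phi_{v_0}$ be a nonzero function in the Bernstein component of the contragredient of the given distinguished representation. Such a function exists by Frobenius reciprocity.

At $v_1$, choose characters $\chi_1,\chi_2,\chi_3$ of $k_{v_1}^\times$ with trivial product and pairwise distinct restrictions to the units. Let $I(\chi)$ be the representation induced from $\otimes_i\,\chi_i\circ\mathrm{Nrd}$. Only the open Bruhat cell contributes to its twisted Jacquet module along $(N,\xi)$, which is therefore the character $(\chi_1\chi_2\chi_3)\circ\mathrm{Nrd}$ of $H_0$. So $I(\chi)$ is distinguished. Let $\Phi_{v_1}$ be a nonzero function in the Bernstein component of $I(\chi)^\vee$.

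At the remaining places other than $w$, take nonzero spherical functions, almost all of them basic. After right translation at finitely many places, we may assume that $\Phi_v(1)\ne0$ for all $v\ne w$.

At $w$, choose a matrix $\Gamma=\mathrm{diag}(a_1,b_1,a_2,b_2,a_3,b_3)$ over the residue field, with six distinct entries and $\sum a_i=\sum b_i=0$. Through the trace pairing it defines a character $\tau_n$ of $K_n/K_{n+1}$, where $K_n$ is the principal congruence subgroup. For large $n$, both $\tau_n$ and $\xi$ are trivial on $H\cap K_n$. Let $\Phi_w$ be supported on $H(k_w)K_n$, with $\Phi_w(gg')=\xi(g)\tau_n(g')$ for $g\in H(k_w)$ and $g'\in K_n$. An irreducible representation containing $\tau_n$ is a principal series whose six characters have distinct restrictions to the units \cite[\S3]{BK}.

Since $X$ is quasi-affine, the support of $\Phi$ contains finitely many rational points. For $n$ large it contains only the base point. So the series
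$$P(g)=\sum_{x\in H(k)\backslash G(k)}\Phi(xg)$$
is nonzero. It is cuspidal because of the choice at $v_0$. It therefore pairs nontrivially with an irreducible cuspidal representation $\Pi$ contained in some $\Fh_\sigma$. Unfolding the pairing shows that $\mathcal P$ is nonzero on $\Pi$, and that the local components of $\Pi^\vee$ lie in the chosen Bernstein components.

The semisimplification of $\sigma|_{W_{k_v}}$ is the semisimple parameter of $\Pi_v$ \cite{GL}. For inner forms of $\GL_6$, the latter is given by the Jacquet--Langlands and local Langlands correspondences \cite{LH}. At $v_0$ it is $\phi$, so $\sigma$ is irreducible. By Theorem \ref{main}, $L(\frac12,\wedge^3\sigma)\neq0$. Since $\wedge^3\sigma$ is self-dual, the functional equation and the product formula \cite{Lau} give
$$\prod_v\epsilon(\sigma_v)=1.$$

The factors at the unramified places are $1$. At $w$, the parameter is a sum of six inertially distinct characters $\theta_i$, so it has no monodromy. Thus $\wedge^3\sigma_w=E\oplus E^*$ with $E=\oplus_{1<i<j}\theta_1\theta_i\theta_j$. The character $\det E=\theta_1^{10}\prod_{j>1}\theta_j^4$ is a square, so $\epsilon(\sigma_w)=\det E(-1)=1$. This proves the first assertion.

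In the second case, $\Pi_{v_1}$ is a distinguished subquotient of $I(\chi')$, where each $\chi_i'$ is an unramified twist of $\chi_i$. Exactness of the twisted Jacquet functor gives $\chi'_1\chi'_2\chi'_3=1$. Since $\sigma$ is pure and the $\chi'_i$ are inertially distinct, Deligne's theorem on local monodromy \cite[1.8.4]{Del} forces $\sigma_{v_1}=\oplus_i\chi'_i\otimes S_2$. Here $S_n$ is the $n$-dimensional special representation. Hence
$$\wedge^3\sigma_{v_1}=S_4\oplus S_2^{\oplus2}\oplus\bigoplus_{i\ne j}\chi'_i(\chi_j')^2\otimes S_2.$$
The last sum consists of three pairs of mutually dual representations with square determinant, so it contributes $1$. Since $\epsilon(\frac12,S_n)=(-1)^{n-1}$, we get $\epsilon(\sigma_{v_1})=-1$. Therefore $\epsilon(\phi)=-1$.
\end{proof}

\subsection{Multiplicities at bounded level}
Let $F$ be any non-archimedean local field with uniformizer $\varpi$, and let $D$ be split or not. Let $K_n$ be the image of $1+\varpi^nM_3(\CO_D)$ in $G(F)$, with $n\geq1$. We take the additive character to have conductor $\CO_F$.

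\begin{lem}\label{level}
There is an integer $n'$, depending only on $n$, with the following property. If $\pi$ is irreducible and $\pi^{K_n}\ne0$, then every nonzero $l\in\Hom_H(\pi,\xi)$ is nonzero on $\pi^{K_{n'}}$.
\end{lem}

\begin{proof}
By the Iwasawa decomposition, $l(\pi(g)v)\ne0$ for some $v\in\pi^{K_n}$ and some $g=\mathrm{diag}(g_1,g_2,g_3)$. Then $\xi$ is trivial on $g(N\cap K_n)g^{-1}$. So $\|g_2^{-1}g_1\|$ and $\|g_3^{-1}g_2\|$ are bounded by a power of $q$ depending only on $n$. We may multiply $g$ on the left by $H_0(F)$, and we claim that we can arrange
$$\|g_j^{-1}g_i\|=\|g_j^{-1}\|\,\|g_i\|\qquad(i\ne j).$$
This is automatic if $D$ is a division algebra. If $D$ is split, it holds once the median of the three vertices $g_i\CO_F^2$ in the tree is the origin. It follows that $g^{-1}(\overline N\cap K_{n'})g\subset K_n$ for some $n'\geq n$ depending only on $n$. Here $\overline N$ is opposite to $N$.

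If $D$ is a division algebra, put $Q=G_0\overline N$. If $D$ is split, extend the geodesics from the origin to the three vertices to ends of the tree that are distinct modulo $\varpi$. Let $B_i$ be their stabilizers, and put $Q=(B_1\times B_2\times B_3)\overline N$.

In both cases $g^{-1}(Q\cap K_{n'})g\subset K_n$, and $K_{n'}=(H\cap K_{n'})(Q\cap K_{n'})$. In the split case, the last equality holds because $\PGL_2$ acts simply transitively on triples of distinct points of $\BP^1$, also over $\CO_F$. Since $\xi$ is trivial on $H\cap K_{n'}$, averaging $\pi(g)v$ over $K_{n'}$ does not change the value of $l$.
\end{proof}

\begin{lem}\label{rank}
If moreover $\pi$ is supercuspidal, then $m(\pi)$ is the rank on $\pi^{K_{n'}}$ of the Hermitian form
$$J(v,v')=\int_{H(F)}\langle\pi(g)v,v'\rangle\,\xi(g)^{-1}dg.$$
\end{lem}

\begin{proof}
For $l\in\Hom_H(\pi,\xi)$, Schur orthogonality gives
$$\|v\|^2\,l(v)=d(\pi)\int_{H(F)\backslash G(F)}\overline{J(\pi(x)v,v)}\;l(\pi(x)v)\,dx.$$
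If $l(v)\neq0$, then $J(\cdot,v)\ne0$. The same identity for the functional $J(\cdot,v)$ then gives $J(v,v)>0$. Conversely, each $J(\cdot,v')$ lies in $\Hom_H(\pi,\xi)$. So the radical of $J$ on $\pi^{K_{n'}}$ is the common kernel of all the $l$. Now apply Lemma \ref{level}.
\end{proof}

\subsection{Close fields}
Fix $q$ and $n$, and put $F'=\BF_q((t))$. If $F$ has residue field $\BF_q$ and absolute ramification index at least $e$, then $\CO_F/\varpi^e\cong\CO_{F'}/t^e$. For any given level and $e$ large, Kazhdan \cite{Kaz} and Badulescu \cite{Bad} identify the Hecke algebras of that level over $F$ and $F'$, for both forms of $G$, by matching double cosets.

The resulting bijection $\pi\leftrightarrow\pi'$ preserves supercuspidality and commutes with the Jacquet--Langlands correspondence \cite{Bad}. It matches Langlands parameters under Deligne's isomorphism of truncated Weil groups \cite{ABPS}. That isomorphism preserves local constants \cite{Del84}, so $\epsilon(\phi)=\epsilon(\phi')$.

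There are finitely many supercuspidal representations $\pi'$ of $\PGL_6(F')$ with $K_n$-fixed vectors. Choose a level $n'$ for which Lemma \ref{rank} applies to all of them and to their transfers $\pi'_D$. Their matrix coefficients of level $n'$ are supported on a fixed finite set of double cosets. The Hecke algebra isomorphism matches these coefficients with those of $\pi$ and $\pi_D$.

The integral of $\xi^{-1}$ over the intersection of $H$ with one of these double cosets is a finite sum over matrices with bounded denominators, modulo a fixed power of the uniformizer. For $e$ large and matching additive characters, it is the same over $F$ and $F'$. So the forms $J$ correspond. By Lemma \ref{rank} there is $e_0=e_0(q,n)$ such that, for $e\ge e_0$,
$$m(\pi)=m(\pi'),\qquad m(\pi_D)=m(\pi'_D),\qquad\epsilon(\phi)=\epsilon(\phi').$$

Over the $p$-adic field $F$, Wan's multiplicity formula gives $m(\pi)+m(\pi_D)=1$ \cite{Wan19}. Over $F'$, Proposition \ref{necessary} shows that $\epsilon(\phi')$ determines which of the two terms is nonzero. Thus \eqref{dich} holds for both $\pi$ and $\pi'$. This proves Theorem \ref{local}(2). Every supercuspidal representation over $F'$ arises in this way for some $n$ and $F$, which proves Theorem \ref{local}(1). \qed

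\end{document}
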